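\documentclass[a4paper,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\renewcommand\labelenumi{(\roman{enumi})}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbf A}\newcommand{\iu}{\mathrm i}
\newcommand{\fA}{\mathfrak A}\newcommand{\fB}{\mathfrak B}
\newcommand{\fs}{\mathfrak s}\newcommand{\fq}{\mathfrak q}
\newcommand{\cP}{\mathcal P}\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}\newcommand{\cD}{\mathcal D}\newcommand{\Ids}{\mathcal I}
\DeclareMathOperator{\Pf}{Pf}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Ind}{Ind}
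\DeclareMathOperator{\Ran}{Ran}

\title[Optimal gap labelling in any dimension]{Beyond integral Wannier diagrams:\\ Optimal gap labelling for magnetic Schr\"odinger operators in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The integrated density of states of a spectral island of a planar Bloch-Landau Hamiltonian is an affine function of the magnetic flux, with integer slope. We determine what remains of this law in dimension $d$, for potentials indexed by a minimal Cantor system. The integrated density of states is a linear combination of the Pfaffians of the flux matrix, and the coefficient of a Pfaffian of size $j$ belongs to an explicit group of frequencies once it is multiplied by $\lfloor (d-j)/2\rfloor!$.

Our main result is that all these factorials are optimal. For every $d\ge4$ and every non-zero constant magnetic field, they are attained simultaneously in a gap of a Schr\"odinger operator whose smooth scalar potential is generated by a primitive substitution. The same substitutions disprove Bellissard's gap labelling conjecture, and its magnetic version due to Benameur and Mathai, in every dimension $d\ge4$. For the real operators $-\frac12\Delta+V$, Bellissard's prediction holds if and only if $d\le5$.
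\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

If a spectral gap of a two-dimensional crystal stays open while the magnetic flux $\varphi$ per unit cell is varied, the density of the states below it moves along a straight line. Wannier \cite{Wa} observed this for the Hofstadter model. For Bloch-Landau Hamiltonians with a bounded $\Z^2$-periodic potential, Cornean, Monaco and Moscolari \cite[Theorem 1.1]{CMM} proved by magnetic perturbation theory that
\begin{equation}\label{eq:CMM}
\Ids=c_0+c_1\varphi,\qquad c_0\in\Q,\quad c_1\in\Z,
\end{equation}
where $c_1$ is the Chern marker. As long as the potential is periodic, the $K$-theory of non-commutative tori \cite{El} yields integer coefficients in every dimension.

For an aperiodic solid the integers must be replaced by frequencies of local patterns. Bellissard \cite{Be} conjectured that, at zero field, the gap labels always lie in the group generated by these frequencies. This is a theorem for $d\le3$ \cite{BKL}. Three proofs for all $d$ were published \cite{BBG,BO,KP}, but they rely on an unjustified integrality property of the Chern character; see \cite{BM1,ADRS,LRT}. Benameur and Mathai formulated the magnetic conjecture and proved it for $d\le3$ and in certain special cases \cite{BM1,BM2}. Their work is referred to in \cite{CMM} as a full proof, but it leaves the general case open.

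The closest results for $d\ge4$ concern zero field. Akkermans, Don, Rosenberg and Schochet \cite[Remark 9.6]{ADRS} noted that the conjecture holds up to a factor $\lceil d/2\rceil!$, and Matui \cite{Ma} proved it up to a factor $2$ for free actions with $d=4,5$. Liu, Rosenberg and Trevi\~no \cite{LRT} found a four-dimensional substitution with non-integral Chern character, and disproved an equivariant variant of the conjecture. Their example does not contradict the conjecture itself, which is presented as unsettled in both \cite{LRT} and \cite{Ma}.

\subsection{Goals and structure}
We settle both conjectures and find the optimal denominators. Theorem \ref{thm:label} extends \eqref{eq:CMM} to all dimensions and to aperiodic potentials. It is the easy half, and follows from the index theorem of \cite{BM1}. The main result is Theorem \ref{thm:sharp}, which shows that none of the denominators can be lowered. To obtain actual spectral gaps, and not only $K$-theory classes, we prove a converse to gap labelling, Theorem \ref{thm:real}.

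These theorems are stated below and proved in Sections \ref{sec:label}, \ref{sec:sharp} and \ref{sec:real}. Appendix \ref{app} contains the homology computation on which the examples rest.

\subsection{The covariant setting}
Let $\Sigma$ be a Cantor set or a single point, with a minimal action $T$ of $\Z^d$ and an invariant probability measure $\mu$. We write $T_1,\dots,T_d$ for the generators and $\Omega=[0,1)^d$. A \emph{potential} is a family $(V_\omega)_{\omega\in\Sigma}$ of real functions on $\R^d$ such that $V_{T^\gamma\omega}=V_\omega(\cdot+\gamma)$ and $\omega\mapsto V_\omega|_\Omega\in L^\infty(\Omega)$ is continuous. It is \emph{local} if this map is locally constant. When $\Sigma$ is a point we obtain the bounded periodic potentials.

For a real antisymmetric $d\times d$ matrix $\Theta$, consider on $L^2(\R^d)$
\[
H_{\Theta,\omega}=\tfrac12(-\iu\nabla-\A)^2+V_\omega,\qquad \A_k(x)=\pi\sum_j\Theta_{jk}x_j .
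\]
Thus $2\pi\Theta_{jk}$ is the flux through a unit square. By minimality, the spectrum does not depend on $\omega$. Let $U$ be a connected set of matrices $\Theta$. A \emph{spectral island over $U$} is given by two continuous functions $E_-<E_+$ on $U$ such that $E_\pm(\Theta)$ lie in the resolvent set. If $\Pi_{\Theta,\omega}$ is the spectral projection onto $(E_-(\Theta),E_+(\Theta))$, the integrated density of states is
\[
\Ids(\Theta)=\cT(\Pi_\Theta):=\int_\Sigma\Tr(\chi_\Omega\Pi_{\Theta,\omega}\chi_\Omega)\,d\mu(\omega).
\]
The \emph{Fermi projection} at $E_+$ corresponds to taking $E_-$ below the spectrum.

Throughout, $I$ denotes a subset of $\{1,\dots,d\}$ of even cardinality, $\Pf(\Theta_I)$ is the Pfaffian of the corresponding submatrix, $\Pf(\Theta_\emptyset)=1$, and
\[
n:=\lfloor d/2\rfloor,\qquad k_I:=\lfloor (d-|I|)/2\rfloor .
\]
Following \cite{BM1}, let $\Z_I[\mu]$ be the group of the numbers $\mu(f)=\int f\,d\mu$, where $f\in C(\Sigma,\Z)$ satisfies
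\begin{equation}\label{eq:ZI}
f\circ T_i-f=\sum_{j\notin I}(g_{ij}\circ T_j-g_{ij})\qquad\text{for all } i\in I,
\end{equation}
with some $g_{ij}\in C(\Sigma,\Z)$. In particular $\Z[\mu]:=\Z_\emptyset[\mu]$ is generated by the measures of the clopen sets. The \emph{magnetic frequency group} is
\[
\cF_\Theta:=\sum_I\Pf(\Theta_I)\,\Z_I[\mu].
\]
Let $\fB_\Theta=C(\Sigma)\rtimes_\Theta\Z^d$ be the twisted crossed product, with the trace $\cT$ induced by $\mu$. The conjecture of Benameur and Mathai \cite[Conjecture 1]{BM1} asserts that
\begin{equation}\label{eq:conj}
\cT\big(K_0(\fB_\Theta)\big)\subset\cF_\Theta .
\end{equation}
Bellissard's conjecture is the case $\Theta=0$, where $\cF_0=\Z[\mu]$.

\begin{theorem}\label{thm:label}
Consider a spectral island over a connected set $U$.
\begin{enumerate}
\item There are constants $c_I$ such that
\begin{equation}\label{eq:label}
\Ids(\Theta)=\sum_I c_I\Pf(\Theta_I)\quad\text{on }U,\qquad k_I!\;c_I\in\Z_I[\mu].
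\end{equation}
If $\Sigma$ is a point, all the $c_I$ are integers. Moreover, $n!\,\cT(K_0(\fB_\Theta))\subset\cF_\Theta$ for every $\Theta$.
\item If $0\in U$ and $d\le5$, then $\Ids(0)\in\Z[\mu]$.
\end{enumerate}
\end{theorem}

For $d=2$ and a periodic potential, this is \eqref{eq:CMM} with $c_0\in\Z$.

\subsection{Optimality of the denominators}
The \emph{order} of a real number modulo a subgroup $G\subset\R$ is its order in $\R/G$.

\begin{theorem}\label{thm:sharp}
Let $d\ge4$ and let $\Theta_0$ be arbitrary. There is a free, minimal and uniquely ergodic $\Z^d$-subshift $\Sigma$, generated by a primitive cubical substitution, with the following properties.
\begin{enumerate}
\item The group $\cT(K_0(\fB_{\Theta_0}))$ contains a number of order exactly $n!$ modulo $\cF_{\Theta_0}$.
\item If $\Theta_0\ne0$, there is a smooth local potential for which $0$ lies in a spectral gap for all $\Theta$ near $\Theta_0$, and the Fermi projection at $0$ satisfies
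\[
\Ids(\Theta)=s+\sum_I\pm\, m^{-k_I}\Pf(\Theta_I)
\]
with integers $s$ and $m$. Every coefficient $c_I$ of this polynomial has order exactly $k_I!$ modulo $\Z_I[\mu]$, and $\Ids(\Theta_0)$ has order exactly $n!$ modulo $\cF_{\Theta_0}$.
\item If $\Theta_0=0$, there is a smooth local potential such that $-\frac12\Delta+V_\omega$ has a gap whose label has order exactly $n!/2$ modulo $\Z[\mu]$.
\end{enumerate}
\end{theorem}

The Pfaffians are linearly independent on any open set. Hence no factorial in \eqref{eq:label} can be replaced by a smaller positive integer. Together, the two theorems give the following.

\begin{corollary}
For any given $\Theta$, the inclusion \eqref{eq:conj} holds for all minimal Cantor systems if and only if $d\le3$. The gap labels of all the operators $H_{\Theta,\omega}$ belong to $\cF_\Theta$ if and only if either $d\le3$, or $\Theta=0$ and $d\le5$.
\end{corollary}

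The potentials in Theorem \ref{thm:sharp} are supplied by the next result, which holds for every $\Sigma$.

\begin{theorem}\label{thm:real}
Let $d\ge3$ and let $e\in M_r(\fB_\Theta)$ be a projection. There is a smooth local potential such that $0$ is in the resolvent set of $H_{\Theta,\omega}$ and the Fermi projection $\Pi$ at $0$ satisfies:
\begin{enumerate}
\item $[\Pi]=[e]$ in $K_0(\fB_\Theta)$, if $\Theta\neq0$;
\item $\cT(\Pi)=2\cT(e)+2r$, if $\Theta=0$.
\end{enumerate}
\end{theorem}

\begin{remark}
One factor of two remains undecided. For the real operators $-\frac12\Delta+V$ with $d\ge6$, our results show that the optimal denominator is $n!/2$ or $n!$, but not which. Also, our substitutions have a very large expansion factor, and we make no claim about special classes of hulls such as cut-and-project sets.
\end{remark}

\section{Proof of Theorem \ref{thm:label}}\label{sec:label}

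\subsection{Continuous families of classes}
The magnetic translations are $(\tau_\gamma f)(x)=e^{\iu\A(\gamma)\cdot x}f(x-\gamma)$. A family of operators $(G_\omega)$ is \emph{covariant} if $\tau_\gamma^*G_\omega\tau_\gamma=G_{T^\gamma\omega}$. Consider the covariant families whose blocks $\chi_\Omega G_\omega\tau_\gamma\chi_\Omega$ are compact, continuous in $\omega$, and zero for large $\gamma$. Their norm closure is $\fA_\Theta\cong\fB_\Theta\otimes\mathcal K(L^2(\Omega))$, so $K_0(\fA_\Theta)=K_0(\fB_\Theta)$. Letting the blocks depend continuously also on $\Theta$ in a compact set $B$, we obtain an algebra $\fA_B$ with fibres $\fA_\Theta$.

A family of classes $x_\Theta\in K_0(\fA_\Theta)$, $\Theta\in U$, is \emph{continuous} if, near each point of $U$, it is obtained by evaluating an element of $K_0(\fA_B)$, where $B$ is a ball centred at that point. The algebra $\fA_{\Theta_0}$ is the inductive limit of the $\fA_B$ as $B$ shrinks to $\Theta_0$. Hence every class at $\Theta_0$ extends locally to a continuous family, and two continuous families which agree at $\Theta_0$ agree near $\Theta_0$.

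By Mehler's formula, the heat kernel of $\frac12(-\iu\nabla-\A)^2$ is $e^{\iu\A(y)\cdot x}$ times a Gaussian in $x-y$ which depends continuously on $\Theta$. So its resolvent belongs to $\fA_B$. Since $V$ is a multiplier of $\fA_B$, a Neumann series shows the same for $H_{\Theta,\omega}$. It follows that spectral gaps persist under small changes of $\Theta$, and that $[\Pi_\Theta]$ is a continuous family.

\subsection{The index theorem}
Let $Y=\Sigma\times_{\Z^d}\R^d$ be the suspension. It fibres over $\T^d$, and we denote by $dx_I$ both the usual integral classes on $\T^d$ and their pull-backs. The \v Cech cohomology of $Y$ is computed by the cubical cochains $(f_J)_J$, where $J\subset\{1,\dots,d\}$ and $f_J\in C(\Sigma,\Z)$. In top degree, integration against $\mu$ defines $\int_\mu:H^d(Y;\Q)\to\R$, which we extend by zero to the other degrees. If $z\in H^{d-|I|}(Y;\Z)$ is represented by $(f_J)$, the cubical formula for the cup product gives
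\begin{equation}\label{eq:cup}
\int_\mu dx_I\,z=\pm\mu(f_{I^c})\in\Z_I[\mu].
\end{equation}
Indeed, the cocycle equations in the directions $I^c\cup\{i\}$ are of the form \eqref{eq:ZI}. For $\xi\in K^d(Y)$ put
\begin{equation}\label{eq:p}
p_\xi(\Theta):=\sum_I\Pf(\Theta_I)\int_\mu dx_I\ch\xi .
\end{equation}

We use the measured twisted index theorem of Benameur and Mathai \cite[Section 3]{BM1}. \emph{For even $d$, the index of the leafwise magnetic Dirac operator with coefficients in $\xi$ defines a homomorphism $\Ind_\Theta:K^0(Y)\to K_0(\fA_\Theta)$, and $\cT(\Ind_\Theta\xi)=p_\xi(\Theta)$.} Other orientation conventions only change signs of coefficients, which play no role here.

\begin{lemma}\label{lem:fam}
In any dimension, the trace of a continuous family over a connected set equals $p_\xi(\Theta)$ for a single $\xi\in K^d(Y)$. Conversely, every $p_\xi$ is the trace of a continuous family defined for all $\Theta$.
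\end{lemma}

\begin{proof}
Let $d$ be even. The square of the magnetic Dirac operator $\cD$ is $(-\iu\nabla-\A)^2$ plus a constant matrix. By Mehler's formula again, the resolvents of $\cD$ are matrices over $\fA_B$. If a bundle is given by a leafwise smooth projection $e$, the twisted operator is a corner of $e\cD e+(1-e)\cD(1-e)$, which differs from $\cD$ by a bounded covariant matrix potential. The index class is built from functions of this operator, so it comes from $K_0(\fA_B)$, for every compact $B$.

The map $\Ind_0$ is the Connes-Thom isomorphism \cite{Co}. If $B$ is the segment from $0$ to $\Theta$, all the evaluations $K_0(\fA_B)\to K_0(\fA_{t\Theta})$ are isomorphisms \cite[Theorem 4.2]{PR}; see also \cite[Section 3]{BM1}. Hence $\Ind_\Theta$ is bijective for every $\Theta$. For a continuous family $x_\Theta$, the class $\Ind_\Theta^{-1}x_\Theta$ is therefore locally constant. Both claims follow.

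If $d$ is odd, add a direction which acts trivially and carries no flux. Then $\fB_\Theta$ becomes $\fB_\Theta\otimes C(\T)$. Both the inclusion of $\fB_\Theta$ and the evaluation at a point of $\T$ preserve continuous families and their traces. Finally, in $K^0(Y\times\T)=K^0(Y)\oplus K^1(Y)$ only the second summand contributes to the trace, and it contributes \eqref{eq:p}.
\end{proof}

\subsection{Proof of (i)}
By Lemma \ref{lem:fam}, $\Ids=p_\xi$ on $U$ for some $\xi$. If $\xi\in K^0(Y)$, the component of $k!\ch\xi$ of degree $2k$ is a Newton polynomial in the Chern classes, hence is the image of an integral class. If $\xi\in K^1(Y)$, regard it as a class on the topological suspension of $Y$, where cup products vanish. There the component of $\ch\xi$ of degree $2k+2$ is $\pm c_{k+1}(\xi)/k!$. So the component of $k!\ch\xi$ of degree $2k+1$ on $Y$ is again integral. In both cases \eqref{eq:cup} gives
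\begin{equation}\label{eq:upper}
k_I!\int_\mu dx_I\ch\xi\in\Z_I[\mu].
\end{equation}
This proves \eqref{eq:label} and the statement about $K_0(\fB_\Theta)$. If $\Sigma$ is a point, then $Y=\T^d$, whose Chern character is integral.

\subsection{Proof of (ii)}
We may assume that $d\in\{4,5\}$. At $\Theta=0$ the spectral projection is real. The real assembly map with coefficients for $\Z^d$ is an isomorphism and commutes with complexification \cite{Sc}, and by Poincar\'e duality its domain is $KO^d(Y)$. Hence $\Ids(0)=\int_\mu\ch\xi$, where $\xi$ is the complexification of an element of $KO^d(Y)$.

Since $KO^j(\mathrm{pt})=0$ for $j=1,2,3,5$, only $H^d(Y;\Z)$ and $H^{d-4}(Y;\Z)$ contribute to $KO^d(Y)$ in the Atiyah-Hirzebruch spectral sequence. Classes of the first kind are pulled back from $S^d$, and those of the second kind from a point or a circle. On these spaces the Chern character is integral. Thus $\Ids(0)\in\Z[\mu]$. \qed

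\section{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

Let $d\ge4$, and let $R$ be the ring of rationals whose denominator is coprime to $n!$.

\begin{proposition}\label{prop:ex}
Let $M$ be a positive multiple of $n!$. There are a positive multiple $m$ of $M$ and a free, minimal, uniquely ergodic subshift, generated by a primitive cubical substitution, such that
\begin{equation}\label{eq:freq}
\Z_I[\mu]\subset k_I!\,m^{-k_I}R\qquad\text{for every }I,
\end{equation}
and such that for some $\xi\in K^d(Y)$
\begin{equation}\label{eq:xi}
p_\xi(\Theta)=\sum_I\pm\,m^{-k_I}\Pf(\Theta_I).
\end{equation}
\end{proposition}

The configurations of the subshift will be discretized maps $\R^d\to\C P^n$, so they carry a class $c$ of degree two. To see the idea, let $d=2n$. On a periodic configuration, the number $c^n$ is divisible by $n!$. However, there are \emph{signed} integer combinations of local patterns, with cancelling boundaries, on which $c^n=1$. We tune a substitution modulo $n!$ so that its frequency vector is proportional to such a combination with coefficients in $R$.

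\subsection{Step 1: the complex of patterns}
Let $Z$ be a finite simplicial complex triangulating $\C P^n$. Its vertices are our \emph{labels}. A labelling of a cubical lattice is \emph{admissible} if the labels of each elementary cube span a simplex of $Z$. Let $X$ be the compact space of admissible labellings of $\Z^d$, with the shift $(T^\gamma\omega)(x)=\omega(x+\gamma)$.

Define a finite cubical complex $\cP$ as follows. For $J\subset\{1,\dots,d\}$, a \emph{$J$-cell} is a copy of $[0,1]^J$ with an admissible labelling of $\{0,1\}^J$. Its faces are obtained by restricting the labelling. This is a version of the Anderson-Putnam complex \cite{AP}, in the dual form due to G\"ahler which is used in \cite{LRT}. The $d$-dimensional cells are called \emph{tiles}, and $\cP_J$ is the subcomplex of the cells whose directions lie in $J$. There is a continuous map
\[
\kappa=(\kappa_1,\kappa_2):\cP\to Z\times\T^d,
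\]
where $\kappa_1$ interpolates the labels multi-affinely and $\kappa_2$ reduces the coordinates modulo $1$. Let $c\in H^2(\cP;\Z)$ be the pull-back of a generator of $H^2(Z;\Z)$, and put
\[
\beta:=\sum_{i<j}dx_i\,dx_j,\qquad\text{so that}\qquad\beta^k=k!\sum_{|J|=2k}dx_J .
\]

A \emph{defect} on $\Z^J$ is a labelling $u$ whose values span a simplex and which equals a constant $a$ outside $\{0,1\}^J$. There are finitely many defects. If $\mathbf a$ is the $J$-cell with all labels equal to $a$, the finite sum
\[
[u]:=\sum_{x\in\Z^J}\big(u|_{x+\{0,1\}^J}-\mathbf a\big)
\]
is a cycle of $\cP_J$. The following fact is proved in Appendix \ref{app}. Homology has integer coefficients.

\begin{lemma}\label{lem:hom}
Let $p=|J|\ge1$. The map $\kappa_*:H_p(\cP_J)\to H_p(Z\times\T^J)$ is onto, and its kernel is generated by the cycles $[u]$ of the defects on $\Z^J$.
\end{lemma}

Let $W\subset H_d(\cP)\subset C_d(\cP)$ be this kernel for $J=\{1,\dots,d\}$. Since $H_*(Z\times\T^d)$ is free, $W$ consists of the cycles annihilated by all the products of $c$ and the $dx_i$. Moreover $W$ is a direct summand of $C_d(\cP)$, because both $C_d(\cP)/H_d(\cP)$ and $H_d(\cP)/W$ are free.

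\subsection{Step 2: the substitution}
Subdivide each edge of $\cP$ into $N$ parts, and each cell accordingly. An admissible labelling of the subdivision defines a continuous map $S:\cP\to\cP$, which sends each small cube homothetically onto the cell with the same directions and labels. It also defines a substitution $S:X\to X$, which replaces each tile by its labelled subdivision, and $ST^\gamma=T^{N\gamma}S$.

\begin{lemma}\label{lem:sub}
For every large $N$ the labelling can be chosen so that:
\begin{enumerate}
\item $S^*c=c+\beta$ and $S^*dx_i=N\,dx_i$;
\item the vertices of $\cP$ keep their labels;
\item the label at a point $y\in\{0,\dots,N\}^d$ of a tile does not change if a coordinate $1$ is replaced by $0$, or a coordinate $N-1$ by $N$;
\item the subdivision of every tile contains a copy of $u|_{[-2,3]^d}$, for every defect $u$ on $\Z^d$;
\item $S_*W\subset n!\,W$.
\end{enumerate}
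\end{lemma}

\begin{proof}
Since $\dim\cP\le2n+1$, there is a map $g:\cP\to Z$ which pulls the generator of $H^2(Z;\Z)$ back to $c+\beta$. As $Z$ is connected, we may deform $g$ so that it sends each vertex to its label and so that, for every label $a$, each tile contains an open cube on which $g\equiv a$. Next we precompose $g$ with the self-map of $\cP$ which applies to every coordinate the function equal to $0$ on $[0,\frac14]$, equal to $1$ on $[\frac34,1]$, and affine in between. This map is homotopic to the identity. The previous properties persist, and the open cubes now lie in $(\frac14,\frac34)^d$.

Label each vertex $y$ of the subdivision by the vertex of $Z$ with the largest barycentric coordinate at $g(y)$, breaking ties by a fixed order. That coordinate is at least $1/v_Z$, where $v_Z$ is the number of vertices of $Z$. For large $N$, all barycentric coordinates of $g$ oscillate by less than $1/v_Z$ on each small cube. Then, for every point $y'$ of a small cube, all the labels of the cube are vertices of the smallest simplex containing $g(y')$. So the labelling is admissible, and the resulting map $S_0$ is such that $\kappa_1S_0$ is linearly homotopic to $g$. Thus $S_0$ satisfies (i), (ii) and (iii). By (i), $S_{0*}W\subset W$.

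Choose a projection $\pi_W:C_d(\cP)\to W$. By Lemma \ref{lem:hom}, for every tile $Q$ there are integers $1\le k(Q,u)\le n!$ such that
\[
\sum_u k(Q,u)\,[u]\equiv-S_{0*}\pi_WQ\pmod{n!\,W}.
\]
For each defect $u$, with background $a$, insert $k(Q,u)$ copies of $u|_{[-2,3]^d}$ into the part of $Q$ where $g\equiv a$, using pairwise disjoint windows. The number of windows is bounded independently of $N$, so they fit if $N$ is large. Let $S$ be the resulting map.

Each insertion takes place inside one simplex of $Z$ and inside $(\frac14,\frac34)^d$. Hence (i), (ii) and (iii) are preserved, while (iv) now holds. Finally $S_*Q=S_{0*}Q+\sum_uk(Q,u)[u]$. Therefore $S_*\equiv S_{0*}(1-\pi_W)$ modulo $n!\,W$, which gives (v).
\end{proof}

From now on we fix a large $N\equiv1\pmod M$ and set
\[
m:=N^2-1 .
\]
Every tile occurs in some defect, so by (iv) the matrix of $S_*$ on $C_d(\cP)$ has strictly positive entries. Its column sums equal $N^d$. By the Perron-Frobenius theorem there is a positive probability vector $\nu$ such that
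\begin{equation}\label{eq:PF}
S_*\nu=N^d\nu,\qquad N^{-ld}S_*^lQ\to\nu\quad(l\to\infty)\quad\text{for every tile }Q.
\end{equation}

\subsection{Step 3: the subshift}
Let $X_l$ be the union of the translates of $S^lX$, and $\Sigma:=\bigcap_lX_l$. The sets $X_l$ are compact, invariant and decreasing, and $S\Sigma\subset\Sigma$.

By (iii), the restriction of $\omega$ to $\{0,1\}^J$ determines $S\omega$ on $[-1,N+1]^J\times[-1,1]^{J^c}$. Hence it determines $S^l\omega$ within distance $N^{l-1}$ of $[0,N^l]^J\times\{0\}$. This is the border forcing property of Kellendonk \cite{Ke}. So, if $f:X\to\Z$ depends on finitely many labels and $l$ is large, the integer
\begin{equation}\label{eq:F}
F_J(Q):=\sum_{y\in\{0,\dots,N^l-1\}^J}f(T^yS^l\omega)
\end{equation}
depends only on the $J$-cell $Q=\omega|_{\{0,1\}^J}$. We write $F$ when $J=\{1,\dots,d\}$.

The sum of $f$ over the block which replaces $Q$ after $l+l'$ substitutions is $\langle F,S_*^{l'}Q\rangle$. Every point of $\Sigma$ is tiled by such blocks. By \eqref{eq:PF}, the averages of $f$ over large cubes converge uniformly on $\Sigma$ to
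\begin{equation}\label{eq:mu}
\mu(f)=N^{-ld}\langle F,\nu\rangle .
\end{equation}
Thus $\Sigma$ is uniquely ergodic. If $f$ is the indicator of a cylinder meeting $\Sigma$, then $F\ne0$ and $\mu(f)>0$. So $\mu$ has full support and $\Sigma$ is minimal. Taking for $f$ the indicator of a tile $Q$, and $l=1$, we see that $\nu(Q)$ is the frequency of $Q$. In particular $\nu$ is a real cycle, by invariance of $\mu$.

To prove freeness, suppose that $\gamma\neq0$ fixes one point of $\Sigma$, hence all of them by minimality. By (iv) there are $\omega,\omega'\in\Sigma$ whose restrictions to $[-2,2]^d$ differ exactly at the origin. Consider the set of points of $[-2N^l,2N^l]^d$ where $S^l\omega$ and $S^l\omega'$ differ. It contains $0$ by (ii), and it is contained in $[-N^l,N^l]^d$. If $N^l\ge|\gamma|$ it is therefore stable under adding $\gamma$, which is absurd. So the action is free and $\Sigma$ is a Cantor set.

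\subsection{Step 4: proof of \eqref{eq:xi}}
There is a cellular map $Y\to\cP$ which sends $(\omega,t)$, $t\in[0,1]^d$, to the point $t$ of the tile $\omega|_{\{0,1\}^d}$. We use it to pull back classes. For $z\in H^d(\cP;\Z)$ we have $\int_\mu z=\langle z,\nu\rangle$. We claim that
\begin{equation}\label{eq:mom}
\int_\mu c^j\theta=m^{-j}\int_{\T^d}\beta^j\theta\qquad\text{for }\theta\in H^{d-2j}(\T^d;\Z).
\end{equation}
This is clear for $j=0$. By (i) and \eqref{eq:PF}, we have $N^{2j}\int_\mu c^j\theta=\int_\mu(c+\beta)^j\theta$. By induction,
\[
(N^{2j}-1)\int_\mu c^j\theta=\sum_{i<j}\binom ji m^{-i}\int_{\T^d}\beta^j\theta=\frac{(m+1)^j-1}{m^j}\int_{\T^d}\beta^j\theta .
\]
Since $m+1=N^2$, the claim follows. In particular, because $n!$ divides $m$,
\begin{equation}\label{eq:int}
\int_\mu c^j\theta\in j!\,m^{-j}\Z\subset k!\,m^{-k}\Z\qquad\text{whenever } j\le k\le n.
\end{equation}

Let $L$ be the line bundle on $Y$ with first Chern class $c$. For even $d$ take $\xi=[L]$, so that $\ch\xi=e^c$. Then \eqref{eq:mom} gives $\int_\mu dx_I\ch\xi=\pm m^{-k_I}$. For odd $d$ take $\xi=[L]\cdot\sum_i[e^{2\pi\iu x_i}]\in K^1(Y)$, so that $\ch\xi=e^c\sum_idx_i$. The conclusion is the same, because each coefficient of $\frac{1}{k!}\beta^k\sum_idx_i$ is an alternating sum of $2k+1$ ones.

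\subsection{Step 5: proof of \eqref{eq:freq} for $I=\emptyset$}
Put $\tilde\nu:=m^n\nu/n!$. By \eqref{eq:int}, the real homology class $\kappa_*\tilde\nu$ is integral. By Lemma \ref{lem:hom} there is an integer cycle $z$ with $\kappa_*z=\kappa_*\tilde\nu$. Then $\tilde\nu-z\in W\otimes\R$, and
\[
(N^d-S_*)(\tilde\nu-z)=(S_*-N^d)z .
\]
The left-hand side belongs to $W\otimes\R$ and the right-hand side is an integer chain, so both belong to $W$. By (v), and since $N\equiv1\pmod{n!}$, the determinant of $N^d-S_*$ on $W$ is congruent to $1$ modulo $n!$. It is thus a unit of $R$, and $\tilde\nu-z\in W\otimes R$.

Hence all the entries of $\nu$ lie in $n!\,m^{-n}R$. As $N$ is a unit of $R$, formula \eqref{eq:mu} gives $\Z[\mu]\subset n!\,m^{-n}R$.

\subsection{Step 6: proof of \eqref{eq:freq} for $I\ne\emptyset$}
Let $J=I^c$ and $p=|J|$. If $p=0$, then $\Z_I[\mu]=\Z$ by minimality, so assume that $p\ge1$. Let $f$ satisfy \eqref{eq:ZI}. Extend $f$ and the $g_{ij}$ to functions of finitely many labels on $X$. By compactness, \eqref{eq:ZI} holds on $X_l$ for large $l$. Fix such an $l$ for which $F$ and $F_J$ are defined.

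Let $\nu_J$ be the vector of frequencies of the $J$-cells, which is a real cycle of $\cP_J$. By \eqref{eq:mu},
\[
\mu(f)=N^{-ld}\sum_{y\in\{0,\dots,N^l-1\}^d}\int_\Sigma f(T^yS^l\omega)\,d\mu(\omega).
\]
Write $y=(y_J,y_I)$. The partial sum over $y_J$ does not depend on $y_I$. Indeed, the image of $\mu$ under $S^l$ is invariant under $N^l\Z^d$, so the right-hand side of \eqref{eq:ZI} sums to zero. Therefore
\begin{equation}\label{eq:slice}
\mu(f)=N^{-lp}\langle F_J,\nu_J\rangle .
\end{equation}

Now let $u$ be a defect on $\Z^J$ with background $a$. Let $\omega\in X$ equal $a$ outside $\Z^J\times\{0\}$. On that slice, let it be the periodic repetition of $u$ with a large period $\ell$ in each direction. By \eqref{eq:ZI}, the sum of $f(T^yS^l\omega)$ over a period in $y_J$ does not depend on $y_I$. For $y_I=0$ this sum is $\langle F_J,[u]\rangle+\ell^pF_J(\mathbf a)$. For $y_I\in N^l\Z^I\setminus\{0\}$ it is $\ell^pF_J(\mathbf a)$. Hence $\langle F_J,[u]\rangle=0$.

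By Lemma \ref{lem:hom}, $F_J$ agrees on cycles with an integer combination of the classes $c^jdx_{J'}$, where $J'\subset J$ and $2j+|J'|=p$. Here $j\le k_I$. By \eqref{eq:cup} and \eqref{eq:int},
\[
\langle c^jdx_{J'},\nu_J\rangle=\pm\int_\mu dx_I\,c^jdx_{J'}\in k_I!\,m^{-k_I}\Z .
\]
Together with \eqref{eq:slice}, this completes the proof of Proposition \ref{prop:ex}. \qed

\subsection{Conclusion of the proof}
Choose a $\Q$-linear map $\lambda:\R\to\Q$ with $\lambda(1)=1$, and a positive integer $M$ such that $M\lambda(\Pf((\Theta_0)_I))\in n!\,\Z$ for all $I$. Apply Proposition \ref{prop:ex}. Since $k_I<n$ for $I\ne\emptyset$, formulas \eqref{eq:freq} and \eqref{eq:xi} give
\[
m^n\lambda(\cF_{\Theta_0})\subset n!\,R,\qquad m^n\lambda(p_\xi(\Theta_0))\in\pm1+n!\,\Z .
\]
So an integer $t$ with $t\,p_\xi(\Theta_0)\in\cF_{\Theta_0}$ lies in $n!\,R$, and is thus a multiple of $n!$. With \eqref{eq:upper}, this shows that $p_\xi(\Theta_0)$ has order exactly $n!$. By Lemma \ref{lem:fam}, part (i) follows. In the same way, \eqref{eq:freq} and \eqref{eq:upper} show that $m^{-k_I}$ has order exactly $k_I!$ modulo $\Z_I[\mu]$.

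Let $x_\Theta$ be a continuous family with trace $p_\xi$. Write $x_{\Theta_0}=[e]-s[1]$, where $e$ is a projection over $\fB_{\Theta_0}$. If $\Theta_0\ne0$, Theorem \ref{thm:real}(i) gives a Fermi projection of class $[e]$ at $\Theta_0$. For $\Theta$ near $\Theta_0$ the gap persists and the class is $x_\Theta+s[1]$. Thus $\Ids=s+p_\xi$, which proves (ii). If $\Theta_0=0$, Theorem \ref{thm:real}(ii) gives a label in $2p_\xi(0)+\Z$, which proves (iii). \qed

\section{Proof of Theorem \ref{thm:real}}\label{sec:real}

We write $e$ as the Fermi projection of a weighted magnetic graph Laplacian with an on-site potential, and then imitate the graph by a continuum operator. Modelling a graph by thin channels is an old idea; see in particular Colin de Verdi\`ere \cite{CdV}. Here we need it uniformly in infinite volume. We put $D:=\nabla-\iu\A$. The constants $C$ do not depend on $\omega$ or on the parameter $\delta$ below.

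\subsection{Step 1: a discrete model}
Choose $r$ points in $\Omega$, and let $\Lambda$ be the union of their $\Z^d$-orbits. The elements of $M_r(\fB_\Theta)$ are covariant families on $\ell^2(\Lambda)$. Pick a selfadjoint one, $h$, of finite range, with entries locally constant in $\omega$, and with $\|h-(1-2e)\|<\frac12$. Then $|h|\ge\frac12$, and the negative spectral projection of $h$ is equivalent to $e$.

If $\Theta=0$ we first make the entries non-positive, by a device known for stoquastic Hamiltonians \cite{JGL}. Let $h_0,h_2$ be the entrywise negative and positive parts of the real part of the matrix $h$. Let $h_1,h_3$ be those of its imaginary part. If $P$ is the cyclic shift on $\C^4$, the matrix
\[
\widehat h:=-\sum_{j=0}^3h_j\otimes P^j-t\,(1+P^2),\qquad t>0,
\]
is real and symmetric, with non-positive entries. On the eigenspaces $P=\pm\iu$ it equals $h$ and $\overline h$. On the eigenspaces $P=\pm1$ it is less than $-1$ if $t$ is large. Its negative spectral projection therefore has trace $2\cT(e)+2r$. In this case we replace $h$ by $\widehat h$, and $r$ by $4r$.

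From now on $e$ denotes the negative spectral projection of $h$. It suffices to find a Fermi projection equivalent to $e$.

For a polygonal path $\Gamma$ from $x\in\Lambda$ to $x'\in\Lambda$, of length $|\Gamma|$, put
\[
\nabla_\Gamma a:=a(x')-e^{\iu\int_\Gamma\A}a(x),\qquad a\in\ell^2(\Lambda).
\]
If $\Theta\neq0$, a detour can change $\int_\Gamma\A$ by any amount. So we can join each pair of distinct sites within the range of $h$ by three paths whose phases $e^{\iu\int_\Gamma\A}$ span $\C$ with non-negative coefficients. If $\Theta=0$ we use a single path. We make these choices $\Z^d$-periodically. Since $d\ge3$, a small perturbation makes the paths simple and disjoint except at their end points, and it preserves the spanning property. Matching first the off-diagonal entries and then the diagonal ones, we obtain
\begin{equation}\label{eq:graph}
\langle a,h_\omega a\rangle=\sum_\Gamma t_\Gamma(\omega)|\nabla_\Gamma a|^2+\sum_{x\in\Lambda}\alpha_x(\omega)|a(x)|^2,\qquad t_\Gamma\ge0,\quad\alpha_x\in\R .
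\end{equation}
The coefficients are locally constant in $\omega$, and satisfy $t_{\Gamma+\gamma}=t_\Gamma\circ T^\gamma$ and $\alpha_{x+\gamma}=\alpha_x\circ T^\gamma$. We now drop the index $\omega$.

\subsection{Step 2: the potential}
Let $\eta,\zeta\in C_0^\infty(\R^d)$ be non-negative. Assume that $\eta$ has integral one and is supported in the unit ball, and that $\zeta=1$ on that ball. Put $\eta_\delta=\delta^{-d}\eta(\cdot/\delta)$, and define $\zeta_\delta$ likewise. For small $\delta>0$ set
\begin{gather*}
w:=\sum_\Gamma t_\Gamma|\Gamma|\int_\Gamma\eta_\delta(\cdot-z)\,ds(z)+\delta\sum_{x\in\Lambda}\zeta_\delta(\cdot-x)+\delta,\qquad
v:=\sum_{x\in\Lambda}\alpha_x\eta_\delta(\cdot-x)+\delta,\\
\fq(f):=\int_{\R^d}\big(w|Df|^2+v|f|^2\big),\qquad V:=\frac12\Big(\frac{\Delta\sqrt w}{\sqrt w}+\frac vw\Big).
\end{gather*}
Then $V$ is a smooth local potential. If $H$ is the corresponding Hamiltonian, an integration by parts gives
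\begin{equation}\label{eq:gs}
\fq(f)=2\langle\sqrt w f,H\sqrt w f\rangle
\end{equation}
in the sense of forms. We compare $\fq$ with $h$ from both sides.

\subsection{Step 3: the lower bound}
For $f\in C_0^\infty(\R^d)$ and $|y|<\delta$, define $a_y\in\ell^2(\Lambda)$ by $a_y(x):=e^{-\iu\A(x)\cdot y}f(x+y)$. Put
\[
b=\mathsf Lf:=\int\eta_\delta(y)\,a_y\,dy,\qquad\rho^2:=\delta^{-d}\int_{|y|<\delta}\|a_y-b\|^2dy,\qquad
\mathcal E:=\delta^{1-d}\sum_{x\in\Lambda}\int_{|y|<\delta}|Df(x+y)|^2dy .
\]
The Cauchy-Schwarz inequality along $\Gamma+y$ gives
\[
|\Gamma|\int_{\Gamma+y}|Df|^2ds\ge\big|f(x'+y)-e^{\iu\int_{\Gamma+y}\A}f(x+y)\big|^2
=\big|a_y(x')-e^{\iu\int_\Gamma\A+\iu O(\delta)}a_y(x)\big|^2 .
\]
The phase error is $\A(y)\cdot(x'-x)-\A(x'-x)\cdot y$, so it is uniform in $\Gamma$. Integrating against $\eta_\delta(y)$ and using \eqref{eq:graph}, we find
\begin{align*}
\fq(f)&\ge\int\eta_\delta(y)\big\{\langle a_y,ha_y\rangle-C\delta\|a_y\|^2\big\}dy+\mathcal E+\delta\|f\|^2\\
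&\ge\langle b,hb\rangle-C\delta\|b\|^2-C\rho^2+\mathcal E+\delta\|f\|^2 .
\end{align*}
In the second line we used that $a_y-b$ has mean zero with respect to $\eta_\delta$.

Next, $|\nabla_ya_y(x)|\le|Df(x+y)|+C\delta|a_y(x)|$. The Poincar\'e inequality on a ball of radius $\delta$ then yields $\rho^2\le C\delta\,\mathcal E+C\delta^4(\rho^2+\|b\|^2)$. For small $\delta$ the term $C\rho^2$ is thus absorbed by $\mathcal E$, up to an error $C\delta^4\|b\|^2$. By density,
\begin{equation}\label{eq:low}
\fq(f)\ge\langle\mathsf Lf,(h-C\delta)\mathsf Lf\rangle+\delta\|f\|^2
\end{equation}
on the whole form domain.

\subsection{Step 4: the upper bound}
We construct a map $\Phi a=\sum_xa(x)\Phi_x$ which does not depend on $\delta$ or $\omega$. Let $\Phi a=a$ on $\Lambda$. At the point $z$ of $\Gamma$ with arclength parameter $s$, set
\[
\Phi a(z):=e^{-\iu\int_z^{x'}\A}\Big(a(x')-\big(1-s/|\Gamma|\big)\nabla_\Gamma a\Big),
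\]
where the integral is taken along $\Gamma$. The tangential component of $D\Phi a$ then has constant modulus $|\nabla_\Gamma a|/|\Gamma|$.

Surround each straight segment by a double cone having that segment as its axis. Take the cones so thin that they meet only at their tips, and there at positive angles. In each cone put $\Phi a(z+y):=e^{\iu\A(z)\cdot y}\Phi a(z)$, for $z$ on the axis and $y$ orthogonal to it. This defines each $\Phi_x$ as a Lipschitz function on the union of $\Lambda$ and the cones. Extend it to a compactly supported Lipschitz function on $\R^d$, in such a way that $\Phi$ commutes with the magnetic translations.

At the interior points of the segments, $D\Phi a$ is continuous and its normal components vanish. Hence $|\Gamma|\int_\Gamma|D\Phi a|^2ds=|\nabla_\Gamma a|^2$. By dominated convergence, as $\delta\to0$,
\begin{equation}\label{eq:up}
\fq(\Phi a)=\langle a,ha\rangle+o(1)\|a\|^2,\qquad\|\mathsf L\Phi-1\|=o(1).
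\end{equation}
The convergence is uniform in $a$ and $\omega$. Indeed, there are finitely many paths and sites modulo $\Z^d$, and each contributes a quadratic form in finitely many of the variables $a(x)$.

\subsection{Step 5: the gap and its class}
Fix a small $\delta$. By \eqref{eq:low}, we have $\fq(f)\ge\delta\|f\|^2$ if $e\mathsf Lf=0$. By \eqref{eq:up}, we have $\fq(\Phi a)\le-\frac14\|a\|^2$ for $a\in\Ran e$, and $e\mathsf L\Phi e$ is invertible on $\Ran e$. So every $f$ in the form domain splits as $f_++f_-$, with $e\mathsf Lf_+=0$ and $f_-\in\Phi\Ran e$. Moreover
\[
\operatorname{Re}\fq(f,f_+-f_-)=\fq(f_+)-\fq(f_-)\ge\varepsilon\big(\|f_+\|^2+\|f_-\|^2\big)
\]
for some $\varepsilon>0$. By \eqref{eq:gs}, $\|H\psi\|\ge\varepsilon'\|\psi\|$ on the domain of $H$, with $\varepsilon'>0$. Thus $0$ is in the resolvent set. Let $\Pi$ be the Fermi projection at $0$.

If $\sqrt wf\in\Ran\Pi$, then \eqref{eq:low} gives $0\ge\fq(f)\ge\delta\|f\|^2-C\|e\mathsf Lf\|^2$. So $e\mathsf Lw^{-1/2}$ is bounded below on $\Ran\Pi$. If $a\in\Ran e$, then
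\[
-\tfrac14\|a\|^2\ge\fq(\Phi a)\ge-2\|V\|_\infty\|\Pi\sqrt w\,\Phi a\|^2 .
\]
So $\Pi\sqrt w\,\Phi$ is bounded below on $\Ran e$.

Both operators are covariant and belong to $\fB_\Theta\otimes\mathcal K(\C^r\oplus L^2(\Omega))$. By polar decomposition, each of $e$ and $\Pi$ is equivalent to a subprojection of the other, so they have the same finite trace. The trace is faithful, because $\mu$ has full support. Hence $e$ and $\Pi$ are equivalent. \qed

\appendix
\section{Homology of the complex of patterns}\label{app}

We prove Lemma \ref{lem:hom} for an arbitrary finite simplicial complex $Z$. We may assume that $J=\{1,\dots,p\}$, and we write $\cP(Z)$ for $\cP_J$.

\subsection{A simplex}
Let $Z=\fs$ be a simplex, and fix one of its vertices $a$. Let $G$ be the free abelian group on the vertices. It has the basis formed by $a$ and the differences $b-a$, $b\ne a$. The chains with direction set $J'$ form the group $G^{\otimes\{0,1\}^{J'}}$. A face map applies the augmentation $G\to\Z$ to the discarded factors.

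This group has a basis indexed by the pairs $(E,u)$, where $E\subset\{0,1\}^{J'}$ and $u$ labels $E$ by vertices other than $a$. The basis element has the factor $u(x)-a$ at $x\in E$, and the factor $a$ elsewhere. A face map sends it to the element $(E,u)$ of the face if $E$ is contained in that face, and to zero otherwise. Hence the chain complex is a direct sum, indexed by the pairs $(E,u)$ up to translation.

The summand with $E=\emptyset$ is the cellular complex of $\T^p$. The map $\kappa_2$ is an isomorphism on it, and vanishes on the other summands.

Let $E\neq\emptyset$. Every cell containing a translate of $E$ must include the directions in which $E$ takes both coordinate values. Each remaining direction is either absent, or present with $E$ lying on one of its two sides. So, up to a shift in degree, the summand is a tensor product of copies of the complex $\Z^2\to\Z$, $(s,t)\mapsto t-s$. Its homology is $\Z$, concentrated in degree $p$. A generator is the sum of all the placements of $(E,u)$ in $\{0,1\}^p$. Expanding the factors $u(x)-a$ shows that this sum equals
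\[
\sum_{E'\subset E}(-1)^{|E\setminus E'|}\,[u_{E'}],
\]
where $u_{E'}$ is the defect equal to $u$ on $E'$ and to $a$ elsewhere.

Thus $\kappa_*:H_j(\cP(\fs))\to H_j(\fs\times\T^p)$ is bijective for $j<p$. It is onto for $j=p$, and its kernel is generated by cycles of defects. Conversely, the cycle of every defect with values in $\fs$ lies in the kernel, because its coefficients add up to zero.

\subsection{The general case}
Let $\mathcal H_j(Z)$ be the relative homology of the map $\kappa:\cP(Z)\to Z\times\T^p$, that is, of its mapping cylinder modulo $\cP(Z)$. We claim that $\mathcal H_j(Z)=0$ for $j\le p$, and that $\mathcal H_{p+1}(Z)$ is generated by the images of the groups $\mathcal H_{p+1}(\fs)$ of the simplices $\fs\subset Z$.

This holds if $Z$ is empty or a simplex. Otherwise $Z=Z_1\cup Z_2$ with two proper subcomplexes. The labels of a cell span a single simplex, so
\[
\cP(Z)=\cP(Z_1)\cup\cP(Z_2),\qquad\cP(Z_1)\cap\cP(Z_2)=\cP(Z_1\cap Z_2).
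\]
The claim follows by induction on the number of simplices, from the Mayer-Vietoris sequence
\[
\mathcal H_j(Z_1)\oplus\mathcal H_j(Z_2)\to\mathcal H_j(Z)\to\mathcal H_{j-1}(Z_1\cap Z_2).
\]
Finally, consider the exact sequence
\[
\mathcal H_{p+1}(Z)\to H_p(\cP(Z))\xrightarrow{\ \kappa_*\ }H_p(Z\times\T^p)\to\mathcal H_p(Z)=0 .
\]
It shows that $\kappa_*$ is onto, and that its kernel is the sum of the images of the kernels for the simplices. These are generated by the cycles of the defects. \qed

\end{document}
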